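\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[round]{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\sP}{\mathbb{P}}
\newcommand{\sQ}{\mathbb{Q}}
\newcommand{\sR}{\mathbb{R}}
\newcommand{\gN}{\mathcal{N}}
\newcommand{\MI}{\mathsf{I}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vpca}{\hat v^{\mathrm{PCA}}}
\newcommand{\pto}{\stackrel{\sP}{\to}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\osc}{osc}

\title{The Phase Transition in Streaming PCA for All Algorithms:\\ Samples, Passes and Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

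\begin{document}
\maketitle

\begin{abstract}
Given $n$ iid samples from $\gN(0,\theta^2vv^\top+I)$ in dimension $d$, offline PCA correlates with $v$ once $n$ exceeds $d/\theta^4$. Dey recently showed that Oja's algorithm, at its best constant step size, needs $d\log d/\theta^4$ samples. We find the threshold for the class of \emph{all} algorithms that make $p$ passes over the data with $s$ bits of memory. For every $p\ge1$ and $d\log^2d\ll s\ll d^2$, it is
\[
n_*=\frac{d}{\theta^4}\cdot\frac{\ell}{1-e^{-\ell}},\qquad \ell=\frac{\log(d^2/s)}{p}.
\]
If $\limsup n/n_*<1$, every such algorithm has vanishing overlap with $v$. If $\liminf n/n_*>1$, an explicit one returns the offline principal component up to a vanishing angle. In particular, no one-pass algorithm with $d^{1+o(1)}$ bits of memory improves on $d\log d/\theta^4$, even in the constant. As the number of passes grows, $n_*$ decreases to the BBP threshold. The lower bound rests on a sharp inequality for the information about $v$ that a small batch of samples can add to an interactive protocol.
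\end{abstract}

\section{Introduction}\label{sec:intro}

Let $x_1,\dots,x_n$ be iid $\gN(0,\Sigma)$ vectors in $\sR^d$, where $\Sigma=\theta^2vv^\top+I$ and $v$ is an unknown unit vector. This is the spiked model of \citet{johnstone}. The leading eigenvector $\vpca$ of the sample covariance matrix has nonvanishing overlap with $v$ when $n/d$ exceeds $1/\theta^4$, the BBP threshold. That matrix has $d^2$ entries, and streaming algorithms are designed to avoid storing it.

\medskip

The best known streaming method is that of \citet{oja}, which keeps one vector $u$ and updates it by $u\leftarrow u+(\delta/d)\ip{x_i}{u}x_i$. \citet{dey} proved that from a random start, with $0<\delta<2\theta^2$ and $n/(d\log d)\to\gamma$, the normalized iterate $\hat v$ satisfies
\begin{align}\label{eq:dey}
|\ip{\hat v}{v}|\pto
\begin{cases}
0,&\gamma<1/(\delta(2\theta^2-\delta)),\\[2pt]
\sqrt{\dfrac{\theta^2-\delta/2}{\theta^2(1+\delta/2)}},&\gamma>1/(\delta(2\theta^2-\delta)).
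\end{cases}
\end{align}
The threshold is smallest at $\delta=\theta^2$, where it equals the BBP threshold multiplied by $\log d$.

\medskip

This is a theorem about one update rule. Could another rule remove the logarithm, or improve the constant? How much is gained from more memory, or from reading the data again?

\medskip

We answer these questions for algorithms that make $p$ passes, keep $s$ bits between samples, and are otherwise unrestricted. Define
\begin{align}\label{eq:nstar}
\Lambda=\log\frac{d^2}{s},\qquad \ell=\frac{\Lambda}{p},\qquad n_*=\frac{d}{\theta^4}\cdot\frac{\ell}{1-e^{-\ell}} .
\end{align}
For $d\log^2d\ll s\ll d^2$ and any $p=p(d)$, we prove that
\begin{align*}
\limsup n/n_*<1&\implies \ip{\hat v}{v}\pto0\quad\text{for every algorithm},\\
\liminf n/n_*>1&\implies |\ip{\hat v}{\vpca}|\pto1\quad\text{for some algorithm}.
\end{align*}
With one pass, the best possible overlap therefore jumps from $0$ to $1$ at $n=d\log(d^2/s)/\theta^4$. The logarithm in (\ref{eq:dey}) is forced by the memory constraint, and even $d^{3/2}$ bits of memory only halve it.

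\medskip

The formula has a simple interpretation. While the overlap is small, a sample can contribute at most a fraction $\theta^4/d$ of the information about $v$ that the algorithm currently holds. When a sample is read again, its new contribution replaces its old one. The information starts at roughly $s/d$ and has to reach order $d$. Most of the paper is spent proving a precise form of this statement for arbitrary algorithms.

\section{Related Works}\label{sec:related}

\paragraph{PCA.} We use the BBP transition in the following form \citep{bbp,paul,bgn}. If $n/d\to x\in(0,\infty)$, then
\begin{align}\label{eq:bbp}
\ip{\vpca}{v}^2\pto\frac{(\theta^4x-1)_+}{\theta^4x+\theta^2}.
\end{align}
If also $\theta^4x>1$, the two largest sample eigenvalues converge to distinct limits greater than $1$.

\paragraph{Online PCA.} Upper bounds for streaming PCA were given by \citet{mcj}, \citet{hardtprice} and \citet{jain}, among others. \citet{bagj} showed that online SGD needs order $d\log d$ samples on problems of information exponent two, and \citet{kovacevic} study the removal of this logarithm by full-batch gradient descent in single-index models. The closest work to ours is \citet{dey}, which proves (\ref{eq:dey}), finds the limit law in the critical window, and observes that the optimal constant agrees with the BBP constant. These results concern particular algorithms. Our algorithm is related to block Krylov methods \citep{musco} and to mini-batch message passing \citep{manoel}. Its analysis uses Gaussian conditioning in the style of \citet{bolthausen}.

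\paragraph{Lower bounds.} \citet{ser} proved that order $\log d$ matrix-vector queries are needed to find the spike of a deformed Wigner matrix. Following \citet{pricewoodruff}, they show that information grows at most geometrically, and they truncate to exclude unusually informative histories. We borrow both ideas. Their algorithms see only matrix-vector products, while ours may compute arbitrary functions of the samples.

Our model of computation is that of \citet{dudejahsu}. They bound the product $nps$ from below for tensor PCA and related problems, and \citet{garg} do so for sparse PCA detection. At tensor order two, the bound of Dudeja and Hsu has the form $nps\gtrsim d^2$, which is no restriction when $n,s\ge d$. \citet{pricexun} prove space lower bounds for PCA on adversarial streams. In noiseless regression, limited memory is known to force a superlinear sample size as the target precision increases \citep{ssv,openai}. We know of no earlier superlinear sample bound for weak recovery in the spiked model that applies to all algorithms able to store a vector.

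\paragraph{Information inequalities.} We pass from streaming to communication by the usual reduction \citep{ams}. The quantity $\Delta$ below is the one in the symmetric strong data processing inequality of \citet{lcv} and \citet{hlps}. They compare it with the total information in the transcript, and we need to compare it with the information about $v$ alone. Transport inequalities were used to compare entropies by \citet{pw}.

\paragraph{Notations.} The uniform law on the unit sphere of $\sR^d$ is $\pi$. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms, and $\ip AB=\tr(A^\top B)$. Projections are orthogonal. Mutual information, entropy and relative entropy are $\MI$, $\Ent$ and $\KL$, in nats. Limits are taken as $d\to\infty$, and $a\ll b$ means $a/b\to0$. An event holds with high probability if its probability tends to $1$. Constants may change from line to line.

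\section{Main Results}\label{sec:main}

Throughout, $\theta>0$ is fixed and known, and $v\sim\pi$. An \emph{$(n,p,s)$-algorithm} reads $x_1,\dots,x_n$ in this order, $p$ times. It keeps a state in $\{0,1\}^s$. Each new state is an arbitrary measurable function of the old state, the current sample, the time, and a random seed independent of $v$ and the data. The output is a unit vector $\hat v$ computed from the final state and the seed. The seed is not charged to the memory. Since the seed can rotate the data at random, the uniform prior is equivalent to the worst case over $v$.

\subsection{Main Recursion}

We first consider a single batch. Fix $\lambda>0$ and $\eps,\sigma\in(0,1)$, and put $m=\lfloor\eps d\rfloor$. Given $v$, let $X\in\sR^{m\times d}$ have iid $\gN(0,I+\lambda vv^\top)$ rows. For a random variable $T$ with finitely many values, define
\begin{align}\label{eq:delta}
\begin{split}
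\Delta(T)&=\MI(v;X)-\MI(v;X\mid T)\\
&=\MI(v;T)-\MI(v;T\mid X)=\MI(X;T)-\MI(X;T\mid v).
\end{split}
\end{align}
The three expressions agree by the chain rule. In our application $T$ lists the memory states at the ends of batches, and $\Delta(T)$ measures how much of its information about $v$ is owed to $X$. We impose two conditions.

\begin{itemize}
\item[(A)] $T$ takes at most $e^h$ values, and $\sP(T=\tau\mid v,X)=a_\tau(X)g_\tau(v)$ with
\[
a_\tau(x)=\E\,\tilde a_\tau\big(\sqrt{1-\sigma^2}\,x+\sigma Z\big).
\]
Here $Z$ is a standard Gaussian matrix, and $\tilde a_\tau,g_\tau$ are measurable with values in $[0,1]$.
\item[(B)] Every projection $P$ of rank at most $m$ that is a function of $(X,T)$ satisfies
\[
\sP(|Pv|^2>C_0\eps)\le e^{-m/2}.
\]
\end{itemize}
Condition (A) is the product structure of a communication protocol, with a little smoothing. Condition (B) says that $v$ has not yet been found. Both can be arranged for any algorithm.

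\begin{lemma}[One batch]\label{lem:batch}
Given $\lambda,C_0$, there are $C,\eps_0>0$ with the following property. For $\eps\le\eps_0$ and $\sigma\in(0,1)$ there are $C',d_0$ such that, for $d\ge d_0$, conditions (A) and (B) imply
\[
\Delta(T)\le(\lambda^2+C\sqrt\eps)\,\eps\,\MI(v;T)+C'\Big(1+\frac hd\Big).
\]
\end{lemma}

The length $h$ of the transcript enters only through $h/d$, and the number of visits to the batch does not enter at all. Summing over batches gives the recursion.

\begin{lemma}[Recursion]\label{lem:recursion}
Fix $\sigma\in(0,1)$ and put $\lambda=\theta^2/(1-\sigma^2)$. There are $C,\eps_0>0$, and for each $\eps\le\eps_0$ there are $C',d_0$, such that the following holds for $d\ge d_0$. Consider a deterministic $(n,p,s)$-algorithm with $s\ge d$. Put
\[
L=\lceil n/m\rceil,\qquad N=pL,\qquad\kappa=(\lambda^2+C\sqrt\eps)\eps,
\]
and assume $N\le d$. Then there are finite numbers $I_t\ge0$, with $I_t=0$ for $t\le0$, such that
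\begin{align}
I_t&\le\kappa\sum_{i=0}^{L-1}I_{t-i}+C'N^2\,\frac sd\qquad(1\le t\le N),\label{eq:recursion}\\
\E\ip{\hat v}{v}^2&\le C'(I_N+1)/d.\label{eq:output}
\end{align}
\end{lemma}

\subsection{Main Theorems}

Let $n,p,s$ depend on $d$, and recall $\Lambda,\ell,n_*$ from (\ref{eq:nstar}).

\begin{theorem}[Subcritical phase]\label{thm:sub}
Suppose $d\le s\ll d^2$ and $\gamma:=\limsup n/n_*<1$. Then every sequence of $(n,p,s)$-algorithms satisfies $\ip{\hat v}{v}\pto0$. If also $p\le\Lambda^2$, then
\[
\E\ip{\hat v}{v}^2\le(s/d^2)^{1-\gamma-o(1)}.
\]
\end{theorem}

\begin{theorem}[Supercritical phase]\label{thm:super}
Suppose $d\log^2d\ll s\ll d^2$, or suppose $p=1$ and $d\log d\ll s\ll d^2$. If $\liminf n/n_*>1$, then there are $(n,p,s)$-algorithms with
\[
|\ip{\hat v}{\vpca}|\pto1 .
\]
\end{theorem}

No estimator has larger mean squared overlap than $\vpca$ (Lemma~\ref{lem:pca}). The two theorems therefore give the optimal limiting overlap on both sides of the threshold. They do not describe the critical window $n=(1+o(1))n_*$. We also do not claim that Theorem~\ref{thm:sub} is sharp for memory below the range of Theorem~\ref{thm:super}.

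\subsection{Properties of $n_*$}

\begin{corollary}\label{cor:regimes}
In the memory range of Theorem~\ref{thm:super}, the transition takes the following forms.
\begin{enumerate}
\item If $p\ll\Lambda$, it occurs at $np=(1+o(1))\,d\log(d^2/s)/\theta^4$, and the optimal overlap jumps from $0$ to $1$.
\item If $n/d\to x\in(1/\theta^4,\infty)$, it occurs at $p=(1+o(1))\log(d^2/s)/r$, where $r$ is the positive root of $r=\theta^4x(1-e^{-r})$. The optimal squared overlap jumps from $0$ to the value in (\ref{eq:bbp}).
\item If $p\gg\Lambda$, it occurs at the BBP threshold $n=(1+o(1))\,d/\theta^4$.
\end{enumerate}
\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor:regimes}]
The function $\psi(\ell)=\ell/(1-e^{-\ell})$ is continuous and strictly increasing, and
\begin{align}\label{eq:psi}
\max(1,\ell)\le\psi(\ell)\le1+\ell .
\end{align}
Now apply the two theorems, noting that $\vpca$ is consistent when $n/d\to\infty$.
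\end{proof}

\subsection{Comparison with Oja's algorithm and offline PCA}

For $p=1$ and $s=d^{1+o(1)}$, we have $n_*\sim d\log d/\theta^4$. Thus Oja's algorithm with $\delta=\theta^2$ has the smallest threshold of any one-pass algorithm with nearly linear memory. Adaptive step sizes, momentum and averaging cannot lower it. At that step size, (\ref{eq:dey}) gives overlap $(2+\theta^2)^{-1/2}$, while Theorem~\ref{thm:super} gives overlap $1$ at the same threshold.

The recursion also explains the agreement of constants noticed by \citet{dey}. The coefficients in (\ref{eq:recursion}) sum to about $\theta^4n/d$, so repeated passes can amplify information exactly above the BBP threshold. In one long pass, the same coefficients give growth at rate $\theta^4/d$ per sample.

\section{An Algorithm Attaining the Threshold}\label{sec:algorithm}

Fix $\eps\in(0,1)$, an integer $w\ge1$ and $\beta_1>1$ such that
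\begin{align}\label{eq:growth}
\theta^4\eps\sum_{i=1}^w\beta_1^{-2i}>1 .
\end{align}
Let $\beta>\beta_1$ solve $\theta^4\eps\sum_{i=1}^w\beta^{-2i}=1$, and put $c_i=\theta^2\sqrt\eps\,\beta^{-i}$, so that $\sum_ic_i^2=1$. Form $L\ge w+1$ batches of $m=\lfloor\eps d\rfloor$ consecutive samples and visit them cyclically. Let $X_{(t)}\in\sR^{m\times d}$ be the batch visited at step $t$.

The algorithm builds $d\times k$ matrices $Q_t$ whose columns are jointly orthonormal. The initial matrices $Q_{1-w},\dots,Q_0$ consist of distinct coordinate vectors. Let $\Pi_t$ project onto the columns of $Q_{1-w},\dots,Q_t$. For $t\ge1$, set
\begin{align}\label{eq:algorithm}
H_t=\sum_{i=1}^wc_iQ_{t-i},\qquad Y_t=\frac{(I-\Pi_{t-1})X_{(t)}^\top X_{(t)}H_t}{\sqrt{md}},\qquad Q_t=Y_t(Y_t^\top Y_t)^{-1/2}.
\end{align}
The query $H_t$ uses only directions found since the previous visit to the same batch. As a result, a reused batch behaves almost like a fresh one.

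\begin{lemma}[Search phase]\label{lem:search}
Let $1\ll k\ll d$ and $N=\lceil\log(d/k)/(2\log\beta_1)\rceil$. There is a constant $\rho>0$ such that $|\Pi_Nv|\ge\rho$ with high probability.
\end{lemma}

After the search phase, a few block power steps extract the estimate from the range of $\Pi_N$. We specify these steps, and the rounding needed to fit in $s$ bits, in the proof of Theorem~\ref{thm:super}.

\section{Proofs and Auxiliary Lemmas}\label{sec:proofs}

We use the following standard facts.
\begin{itemize}
\item \emph{Entropy inequality.} $\E_\nu f\le\KL(\nu\|\mu)+\log\E_\mu e^f$.
\item \emph{Transport inequality} \citep{talagrand}. If $\mu$ is a standard Gaussian law, then $X\sim\nu$ and $X'\sim\mu$ can be coupled so that $\E|X-X'|^2\le2\KL(\nu\|\mu)$. In particular, $|\E X|^2\le2\KL(\nu\|\mu)$.
\item \emph{Bakry--\'Emery criterion} \citep{bgl}. If the Riemannian Hessian of $U$ on the sphere is at most $d-2-\alpha$ with $\alpha>0$, then the law proportional to $e^U\pi$ satisfies $\mathrm{Var}(f)\le\alpha^{-1}\E|\nabla f|^2$.
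\item \emph{Matrix norms} \citep{vershynin}. For $j\ge k$, the singular values of a standard Gaussian $j\times k$ matrix lie within $\sqrt k+u$ of $\sqrt j$ with probability at least $1-2e^{-u^2/2}$. A matrix with at most $d$ rows and columns, and independent centered entries in $[-1,1]$, has norm at most $C\sqrt d$ with probability at least $1-2e^{-d}$.
\end{itemize}
Write a standard Gaussian vector as its length times its direction, and apply Jensen's inequality to the squared length. For a fixed projection $P$ and $0<u<1$, this gives
\begin{align}\label{eq:mgf}
\int e^{ud|Pv|^2/2}\,\pi(dv)\le(1-u)^{-\rank(P)/2}.
\end{align}
If $P$ is a function of $T$, the entropy inequality then yields
\begin{align}\label{eq:overlapinfo}
\frac{ud}2\,\E|Pv|^2\le\MI(v;T)+\frac{\E\rank P}{2}\log\frac1{1-u}.
\end{align}

For a symmetric matrix $A$, let $F(A)=\log\int e^{v^\top Av}\pi(dv)$, and let $\osc(A)$ be the difference between its extreme eigenvalues. The function $F$ is convex and depends only on the eigenvalues.

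\begin{lemma}\label{lem:F}
Fix $\alpha<1$. If $d$ is large and $\osc(A),\osc(A')\le\alpha d/2$, then, with $C=C(\alpha)$,
\[
0\preceq\nabla F(A)\preceq\frac CdI,\qquad F(A')\le F(A)+\ip{\nabla F(A)}{A'-A}+\frac C{d^2}\|A'-A\|_F^2 .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:F}]
The Riemannian Hessian of $v^\top Av$ is at most $2\osc(A)$. Hence the law proportional to $e^{v^\top Av}\pi$ satisfies $\mathrm{Var}(f)\le(C/d)\E|\nabla f|^2$. This law is even, so taking $f$ linear gives $\nabla F(A)=\E vv^\top\preceq(C/d)I$. For symmetric $B$,
\[
\nabla^2F(A)[B,B]=\mathrm{Var}(v^\top Bv)\le\frac{4C}d\E|Bv|^2\le\frac{4C^2}{d^2}\|B\|_F^2 .
\]
Since $\osc$ is convex, the same bound holds on the segment from $A$ to $A'$.
\end{proof}

We now prove the inequality for one batch. The proof splits the posterior second moment of $v$ into a bulk and a part with large eigenvalues. Integration by parts controls the large part. A transport argument shows that the bulk contributes only about $h/d$.

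\begin{proof}[Proof of Lemma \ref{lem:batch}]
Put
\[
b=\frac\lambda{1+\lambda},\qquad S=X^\top X,\qquad J=1+\MI(v;T\mid X),\qquad\delta=\eps^2,\qquad\Gamma=\delta^{-3}.
\]
We may assume $\Delta(T)\ge0$, so that $J\le1+\MI(v;T)$. Constants $C$ depend only on $\lambda,C_0$, and constants $C'$ may also depend on $\eps,\sigma$. The symbol $\Err$ denotes any quantity of the form
\[
C\delta J+C'(1+h/d).
\]
By the arithmetic-geometric mean inequality, $C'\sqrt{J(1+h/d)}\le\Err$.

Let $\mu$ be the standard Gaussian law on $\sR^{m\times d}$. Given $v$, the density of $X$ with respect to $\mu$ is
\[
\mathcal L_v(x)=(1+\lambda)^{-m/2}e^{b|xv|^2/2}.
\]
Call $x$ \emph{good} if $b\|x\|^2\le(1+b)d/2$. We can write $X=Z+\sqrt\lambda\,\xi v^\top$ with $Z,\xi$ standard Gaussian. So for small $\eps$, both $X$ and a sample from $\mu$ are good except with probability exponentially small in $d$. Such events contribute $o(1)$ to expectations of polynomially bounded quantities. We will therefore use $\|S\|\le Cd$ inside these expectations without further comment.

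\medskip\noindent\emph{Step 1: the posterior second moment.}
Let
\[
R=\E[vv^\top\mid X,T],\qquad R_0=\E[vv^\top\mid X]=\nabla F(bS/2).
\]
Let $\mathcal J$ be the relative entropy of the law of $v$ given $(X,T)$ with respect to its law given $X$. Then $\E\mathcal J=J-1$. Suppose $X$ is good, and put $c_*=(1-b)/16$. Lemma~\ref{lem:F} with $\alpha=(3+b)/4$ gives $dR_0\preceq CI$. Combined with the entropy inequality, it also gives
\begin{align}\label{eq:quad}
d\ip B{R-R_0}\le\mathcal J+C\|B\|_F^2\qquad\text{for symmetric $B$ with }\|B\|\le c_* .
\end{align}
Let $P_K$ be the spectral projection of $R$ onto eigenvalues greater than $K/d$. Then $K\rank P_K\le d\tr(RP_K)$. Take $B=c_*P_K$ in (\ref{eq:quad}). For $K\ge K_0$, where $K_0=K_0(\lambda)$ is large, we obtain $d\tr(RP_K)\le C\mathcal J$.

Next, the matrix $E=d(R-RP_K-R_0)$ has norm at most $K$. Taking $B=c_*E/K$ gives
\[
\frac{c_*}K\|E\|_F^2\le\mathcal J+c_*d\tr(RP_K)+\frac C{K^2}\|E\|_F^2,
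\]
so $\|E\|_F^2\le CK\mathcal J$ if $K_0$ is large enough. Taking expectations, for every $K\ge K_0$,
\begin{align}\label{eq:three}
\E\tr(RP_K)\le\frac{CJ}d,\qquad\E\rank P_K\le\frac{CJ}K,\qquad\E\|R-RP_K-R_0\|_F^2\le\frac{CKJ}{d^2}.
\end{align}
The intervals $(K,\Gamma K]$ with $K=K_0\Gamma^i$, $0\le i<\lceil\delta^{-2}\rceil$, are disjoint. By the first bound in (\ref{eq:three}), one of these deterministic values $K\le C'$ satisfies
\begin{align}\label{eq:gap}
\E\tr\big(R(P_K-P_{\Gamma K})\big)\le C\delta^2J/d .
\end{align}
Fix this $K$ and define
\[
P=P_{\Gamma K},\qquad R_\flat=R-RP_K,\qquad q=|Pv|^2,\qquad y=v^\top PSv .
\]
Since $\tr R=1$, we have $\rank P\le d/(\Gamma K)\le m$, so (B) applies to $P$. Since $P$ commutes with $R$,
\begin{align}\label{eq:y}
\E y=\E\tr(SRP)=\E|XPv|^2\le CJ .
\end{align}

\medskip\noindent\emph{Step 2: the large eigenvalues.}
We claim that
\begin{align}\label{eq:large}
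\E y\le(1+C\sqrt\eps)(1+\lambda)^2m\,\E q+\Err .
\end{align}
Choose a smooth convex function $\varphi$ with $\varphi=0$ on $(-\infty,K/d]$ and $\varphi'=1$ on $[2K/d,\infty)$. For $r\ge0$,
\[
(r-2K/d)_+\le\varphi(r)\le r\varphi'(r)\le r .
\]
Put $\Phi=\varphi(R)$, and discard values of $T$ that have probability zero. On $\{T=\tau\}$, the density of $X$ with respect to $\mu$ is $a_\tau(x)\int g_\tau(v)\mathcal L_v(x)\pi(dv)$. Its logarithmic gradient at $X$ is $\zeta+bXR$, where $\zeta=\nabla\log a_T(X)$.

Apply Gaussian integration by parts to the vector field $x\mapsto x\Phi$, separately for each $\tau$. This is justified because $a_\tau$ and its gradient are bounded, and the field and its derivative grow polynomially. We get
\begin{align}\label{eq:ibp}
\E\tr(S\Phi)=\E\,\mathrm{div}(X\Phi)+b\,\E\tr(SR\Phi)+\E\ip\zeta{X\Phi}.
\end{align}

We first bound the last term. Differentiating the Gaussian kernel in (A) shows that $\nabla\log a_\tau(x)$ is $\sqrt{1-\sigma^2}/\sigma$ times the mean of a law whose density with respect to $\mu$ is at most $1/a_\tau(x)$. By the transport inequality and $g_\tau\le1$,
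\[
\E\|\zeta\|_F^2\le\frac2{\sigma^2}\E\log\frac1{a_T(X)}\le\frac2{\sigma^2}\Ent(T\mid v,X)\le\frac{2h}{\sigma^2}.
\]
Differentiating $\sum_\tau a_\tau(x)g_\tau(v)=1$ gives $\E[\zeta\mid v,X]=0$. Hence $\E\ip\zeta{XR_0}=0$, and also $\E\ip\zeta{XR}=\E\ip\zeta{Xvv^\top}=0$. Moreover, $\|R-\Phi-R_\flat\|_F^2\le(2K/d)^2\rank P_K$. By Cauchy--Schwarz and (\ref{eq:three}),
\begin{align}\label{eq:score}
\E\ip\zeta{X\Phi}=-\E\ip\zeta{X(R-\Phi-R_0)}\le\frac C\sigma\sqrt{\frac{hKJ}d}\le\Err .
\end{align}

To compute the divergence at a given point, use an eigenbasis of $R$ at that point, with eigenvalues $r_i$. Let $\varphi_{ij}=(\varphi(r_i)-\varphi(r_j))/(r_i-r_j)\in[0,1]$, interpreted as $\varphi'(r_i)$ when $r_i=r_j$. The derivative of a matrix function is given by $\partial\Phi_{ij}=\varphi_{ij}\,\partial R_{ij}$. The posterior law of $v$ is proportional to $g_T(v)\mathcal L_v(X)\pi(dv)$, so
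\[
\frac{\partial R_{ij}}{\partial X_{lj}}=b\,\mathrm{Cov}\big(v_iv_j,(Xv)_lv_j\mid X,T\big).
\]
It follows that
\begin{align*}
\mathrm{div}(X\Phi)&=m\tr\Phi+\sum_{l,i,j}X_{li}\,\varphi_{ij}\frac{\partial R_{ij}}{\partial X_{lj}}\\
&=m\tr\Phi+b\,\E\Big[\sum_{i,j}\varphi_{ij}v_i(Sv)_iv_j^2\,\Big|\,X,T\Big]-b\sum_i\varphi'(r_i)r_i^2S_{ii}.
\end{align*}
The last sum is at least $\tr(SR\Phi)$, because $r\varphi'(r)\ge\varphi(r)$. Also $(1-2/\Gamma)RP\preceq\Phi\preceq RP_K$. So (\ref{eq:gap}), (\ref{eq:y}), (\ref{eq:ibp}) and (\ref{eq:score}) give
\begin{align}\label{eq:ibp2}
\E y\le m\,\E q+b\,\E\sum_{i,j}\varphi_{ij}v_i(Sv)_iv_j^2+\Err .
\end{align}

Let $\chi_{ij}$ be the indicator that $\max(r_i,r_j)>\Gamma K/d$. When $\chi_{ij}=1$, convexity gives $\varphi_{ij}\ge1-2/\Gamma$. When $\max(r_i,r_j)\le K/d$, we have $\varphi_{ij}=0$. Thus
\[
|\varphi_{ij}-\chi_{ij}|\le\Omega_{ii}+\Omega_{jj},\qquad\text{where }\Omega=(P_K-P)+(2/\Gamma)P\preceq P_K .
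\]
Replacing $\varphi_{ij}$ by $\chi_{ij}$ therefore changes the sum in (\ref{eq:ibp2}) by at most
\[
(v^\top\Omega v)^{1/2}\,|P_KSv|+\|S\|\,v^\top\Omega v .
\]
By (\ref{eq:three}) and (\ref{eq:gap}), $\E v^\top\Omega v\le C\delta^2J/d$. Splitting $R=R_\flat+RP_K$, we also have
\[
\E|P_KSv|^2=\E\tr(P_KSRS)\le\E\Big[\|S\|^2\Big(\frac Kd\rank P_K+\tr(RP_K)\Big)\Big]\le CdJ .
\]
So the replacement costs at most $C\delta J$ in expectation. The new sum is
\[
\sum_{i,j}\chi_{ij}v_i(Sv)_iv_j^2=y+q|Xv|^2-qy .
\]
Since $|Xv|^2\sim(1+\lambda)\chi^2_m$, we have $|Xv|^2\le(1+\eps)(1+\lambda)m$ except with exponentially small probability. By (B), $\E q^2\le C_0\eps\,\E q+e^{-m/2}$. Using $|y|\le|XPv||Xv|$ and (\ref{eq:y}), we find
\[
\E|qy|\le(\E y)^{1/2}\big(\E q^2|Xv|^2\big)^{1/2}\le C\sqrt\eps\,(\E y+m\,\E q)+o(1).
\]
As $b(1+\lambda)=\lambda$, inequality (\ref{eq:ibp2}) becomes
\[
(1-b-C\sqrt\eps)\,\E y\le(1+\lambda+C\sqrt\eps)\,m\,\E q+\Err .
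\]
This proves (\ref{eq:large}), because $1-b=1/(1+\lambda)$.

\medskip\noindent\emph{Step 3: revealing the large eigenspace.}
The $d\times k$ matrices with orthonormal columns lie in the unit ball of a normed space of dimension $dk$. By the volume bound, projections of rank $k$ have a $\delta$-net in operator norm of size at most $(5/\delta)^{dk}$. Let $\hat P$ be a net point of the same rank as $P$ with $\|\hat P-P\|\le\delta$. Put
\[
T'=(T,\hat P),\qquad\hat q=|\hat Pv|^2 .
\]
Since $\hat P$ is a function of $(X,T)$, we have $\MI(v;T'\mid X)=J-1$. Hence
\begin{align}\label{eq:Tprime}
\Delta(T)\le\Delta(T'),\qquad\MI(v;T')\le J+\Delta(T').
\end{align}
From $R\succeq PRP$ and $P\hat PP\succeq(1-\delta^2)P$ we get
\begin{align}\label{eq:qhat}
\E\hat q\ge(1-\delta^2)\,\E q .
\end{align}
By (\ref{eq:three}), $\E\rank P\le CJ/(\Gamma K)$. Therefore
\[
\Ent(T')\le h+\log(d+1)+d\log(5/\delta)\,\E\rank P\le h+d+C\delta^2dJ/K .
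\]
The relative entropy of the law of $X$ given $T'$ with respect to $\mu$ has mean $\MI(X;T')+\KL(\mathrm{Law}(X)\|\mu)\le\Ent(T')+Cm$. Apply the transport inequality for each value of $T'$. This gives $X'\sim\mu$, independent of $T'$ and conditionally independent of $v$ given $(X,T')$, with $\E\|X-X'\|_F^2\le2\Ent(T')+Cm$. For $S'=X'^\top X'$ we obtain
\begin{align}\label{eq:transport}
d^{-2}\,\E\|S-S'\|_F^2\le C(1+h/d)+C\delta^2J/K .
\end{align}

Let $v'=(I-\hat P)v$, which is a function of $(v,T')$. By data processing and the entropy inequality,
\begin{align*}
\MI(v;X\mid T')\ge\MI(v;X'\mid T')&=\E\,\KL\big(\mathrm{Law}(X'\mid v,T')\,\|\,\mu\big)\\
&\ge\frac b2\E|X'v'|^2+\frac m2\E\log(1-b|v'|^2).
\end{align*}
Here $1-b|v'|^2=(1+\lambda\hat q)/(1+\lambda)$. On the other hand, $\MI(v;X)\le\E\log\mathcal L_v(X)$. Subtracting,
\begin{align}\label{eq:master}
\Delta(T')\le\frac b2\E\big[|Xv|^2-|X'v'|^2\big]-\frac m2\E\log(1+\lambda\hat q).
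\end{align}

\medskip\noindent\emph{Step 4: the bulk.}
By (\ref{eq:gap}) and (\ref{eq:y}),
\[
\E|Xv|^2=\E\ip SR\le\E y+\E\ip S{R_\flat}+\Err .
\]
The matrices $(I-\hat P)R_\flat(I-\hat P)$ and $R_\flat$ differ by at most $2(K/d)\rank P$ in nuclear norm, and this has mean at most $CJ/(\Gamma d)$. Since $R\succeq R_\flat$,
\[
\E|X'v'|^2=\E\ip{S'}{(I-\hat P)R(I-\hat P)}\ge\E\ip{S'}{R_\flat}-\Err .
\]
By Cauchy--Schwarz, (\ref{eq:three}) and (\ref{eq:transport}),
\[
\E\ip{S-S'}{R_\flat-R_0}\le C\sqrt{KJ(1+h/d)}+C\delta J\le\Err .
\]
By Lemma~\ref{lem:F} and (\ref{eq:transport}),
\[
\frac b2\E\ip{S-S'}{R_0}\le\E F(bS/2)-\E F(bS'/2)+\Err .
\]
The difference of expectations depends only on the marginal laws of $X$ and $X'$, so we may compute it under another coupling. Write $X=Z(I+\lambda vv^\top)^{1/2}$ with $Z\sim\mu$. Then $XX^\top-ZZ^\top=\lambda Zvv^\top Z^\top$ is positive semidefinite, with mean trace $\lambda m$. Pad $XX^\top$ and $ZZ^\top$ with zeros to size $d\times d$. They then have the spectra of $X^\top X$ and $Z^\top Z$. Convexity of $F$ and the bound $\nabla F\preceq(C/d)I$ show that the difference of expectations is at most $Cm/d+o(1)$. Altogether,
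\begin{align}\label{eq:bulk}
\E\big[|Xv|^2-|X'v'|^2\big]\le\E y+\Err .
\end{align}

\medskip\noindent\emph{Step 5: conclusion.}
Condition (B) for $\hat P$ gives $m\,\E\log(1+\lambda\hat q)\ge(\lambda-C\eps)m\,\E\hat q-o(1)$. Insert this, (\ref{eq:bulk}), (\ref{eq:large}) and (\ref{eq:qhat}) into (\ref{eq:master}). Since $b(1+\lambda)^2-\lambda=\lambda^2$, we get
\[
\Delta(T')\le\frac m2(\lambda^2+C\sqrt\eps)\,\E\hat q+\Err .
\]
By (\ref{eq:overlapinfo}) with $u=1-\eps$, and (\ref{eq:Tprime}),
\[
(1-\eps)\frac d2\E\hat q\le J+\Delta(T')+C\delta J .
\]
Hence $\Delta(T')\le(\lambda^2+C\sqrt\eps)\eps\,(J+\Delta(T'))+\Err$. Move the term $\Delta(T')$ to the left. The lemma follows from $\delta=\eps^2$, $\Delta(T)\le\Delta(T')$ and $J\le1+\MI(v;T)$.
\end{proof}

Next we arrange conditions (A) and (B) for a streaming algorithm.

\begin{proof}[Proof of Lemma \ref{lem:recursion}]
By appending samples that the algorithm ignores, assume $n=Lm$. Realize the $j$th batch of $m$ samples as $\sqrt{1-\sigma^2}X^j+\sigma Z^j$. Here $X^j$ has iid $\gN(0,I+\lambda vv^\top)$ rows, $Z^j$ is standard Gaussian, and all these matrices are independent given $v$.

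Let $j(t)$ be the batch read at step $t\le N$, and let $W_t$ be the memory state after it. The state $W_t$ is a function of $W_{t-1}$ and batch $j(t)$. Thus the indicator that $W_{\le t}=(W_1,\dots,W_t)$ takes a given value is a product of indicators, one for each batch.

Define
\[
f_t(v,w)=\frac{\sP(W_{\le t}=w\mid v)}{\sP(W_{\le t}=w)},\qquad f_0=1,
\]
and let $t_*$ be the first $t$ with $f_t(v,W_{\le t})>e^m$, or $\infty$ if there is none. We use the stopped transcript
\[
T_t=\big(W_{\le t\wedge t_*},\,\mathbf 1\{t_*\le t\}\big),\qquad I_t=\MI(v;T_t).
\]
For a fixed value of the transcript, stopping is a condition on $v$ alone. Integrating out everything except $(v,X^j)$ shows that $T_t$ satisfies (A) for each $X^j$, with $h=Ns$.

\medskip\noindent\emph{Condition (B).}
Fix $j,t$ and a projection $P(X^j,T_t)$ of rank at most $m$. Split according to the value $u$ of $t\wedge t_*$ and the value of the stopping indicator. There are at most $2N$ cases. Fix one, write $W=W_{\le u-1}$, and let $Y$ consist of the pairs $(X^i,Z^i)$ for $i\in\{j,j(u)\}$. In this case $f_{u-1}(v,W)\le e^m$, and $P$ agrees with a projection $P'(Y,W)$ of rank at most $m$.

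Let $\sQ$ be the law obtained by making the matrices $X^i$ in $Y$ standard Gaussian and independent of $v$. By the product structure, $v$ and $Y$ are independent given $W$ under $\sQ$. Let $\mathcal L=d\sP/d\sQ$ and $r=\sP(W\mid v)/\sQ(W\mid v)$. Under $\sP$, $\log\mathcal L$ is stochastically bounded by $(\lambda/2)\chi^2_{2m}$. Hence
\[
\sP(\mathcal L>e^{Cm})\le e^{-m},\qquad\sP(r<e^{-m})\le e^{-m}.
\]
The joint law of $(v,Y,W)$ under $\sP$ is
\[
\mathcal L\,\pi(dv)\,\sQ(W\mid v)\,\sQ(dY\mid W)=\frac{\mathcal Lf_{u-1}}r\,\pi(dv)\,\sP(W)\,\sQ(dY\mid W).
\]
Under $\pi(dv)\sP(W)\sQ(dY\mid W)$, the vector $v$ is independent of $P'$. So (\ref{eq:mgf}), with parameter $1/2$, gives
\[
\sP\big(f_{u-1}\le e^m,\ |P'v|^2>C_0\eps\big)\le2e^{-m}+e^{(C+2)m}2^{m/2}e^{-C_0m/4}\le3e^{-m}
\]
for a suitable $C_0=C_0(\lambda)$. Since $6Ne^{-m}\le e^{-m/2}$ for large $d$, condition (B) holds.

\medskip\noindent\emph{The recursion.}
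Let $\Delta_j$ be the quantity (\ref{eq:delta}) for $X^j$. It vanishes on the empty transcript. We pass from $T_{t-1}$ to $T_t$ by appending $W_t$, unless we have stopped, and then the stopping indicator.

Appending $W_t$ with $j(t)=j$ changes only the factor $a$ in (A). The new symbol is then independent of $v$ given $X^j$ and the old transcript. So $\MI(v;T\mid X^j)$ is unchanged, and $\Delta_j$ increases by exactly the increase of $\MI(v;T)$.

Appending any other symbol changes only the factor $g$. Then $\MI(X^j;T\mid v)$ is unchanged, and $\Delta_j$ does not decrease, by the last expression in (\ref{eq:delta}).

Thus $\Delta_j$, evaluated just after the latest visit to batch $j$, bounds the total increase of $\MI(v;T)$ due to all visits to that batch. Each stopping indicator adds at most $\log2$. Therefore
\[
I_t\le t\log2+\sum_{i=0}^{\min(L,t)-1}\Delta_{j(t-i)}(T_{t-i}),
\]
and Lemma~\ref{lem:batch} gives (\ref{eq:recursion}).

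\medskip\noindent\emph{The output.}
Consider the set of pairs $(v,T_N)$ for which $T_N$ records a stop, at a time $u$ say, and $f_u(v,W_{\le u})>e^m$. It has probability $\sP(t_*\le N)$ under the joint law. Under the product of the marginals it has probability at most $e^{-m}$, since $\int f_u(v,w)\pi(dv)=1$. The entropy inequality, applied to $m$ times its indicator, gives
\[
m\,\sP(t_*\le N)\le I_N+\log2 .
\]
On $\{t_*>N\}$, the output is a function of $T_N$. Now (\ref{eq:overlapinfo}) for projections of rank one proves (\ref{eq:output}).
\end{proof}

We need two facts about offline PCA. Let $\nu_1\ge\dots\ge\nu_d$ be the eigenvalues of $\sum_{i\le n}x_ix_i^\top$, and write $v=v_1\vpca+v_\perp$ with $v_\perp\perp\vpca$.

\begin{lemma}\label{lem:pca}
Every estimator satisfies $\E\ip{\hat v}v^2\le\E v_1^2$. Every projection $\Pi$ computed from the data satisfies
\[
\E\big[v_1^2|\Pi v_\perp|^2\mid x_1,\dots,x_n\big]\le\frac{1+\theta^2}{\theta^2}\cdot\frac{\rank\Pi}{\nu_1-\nu_2}.
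\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:pca}]
Put $b=\theta^2/(1+\theta^2)$. In the sample eigenbasis, the posterior density is proportional to $\exp(\frac b2\sum_i\nu_iv_i^2)$. It is invariant under sign changes of the coordinates, so cross terms vanish in both claims. Integrate $v_1v_i$ by parts along the rotation field $v_1\partial_i-v_i\partial_1$. Under the posterior, this gives
\[
\E[v_1^2-v_i^2]=b(\nu_1-\nu_i)\,\E[v_1^2v_i^2].
\]
The right side is nonnegative, which proves the first claim. The left side is at most $1$, which proves the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sub}]
Fix $\gamma'\in(\gamma,1)$. By passing to subsequences, we may treat $p>\Lambda^2$ and $p\le\Lambda^2$ separately.

If $p>\Lambda^2$, then $\ell\to0$, so $n\le\gamma'd/\theta^4$ for large $d$. Apply Lemma~\ref{lem:pca} and (\ref{eq:bbp}) with $\lceil\gamma'd/\theta^4\rceil$ samples to get $\E\ip{\hat v}v^2\to0$.

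Now let $p\le\Lambda^2$. Condition on the seed and apply Lemma~\ref{lem:recursion}. This is allowed because (\ref{eq:psi}) gives $N\le C'p(1+\ell)\le C'\Lambda^2\le d$. Put $u=\gamma'\ell/L$. Then
\[
\kappa\sum_{i=0}^{L-1}e^{-ui}\le\kappa(1-e^{-\ell})\Big(1+\frac1u\Big)\le\kappa+\frac{\kappa L}{\gamma'\psi(\ell)}.
\]
We have $\eps L\le(1+o(1))n/d+\eps$ and $\psi(\ell)=\theta^4n_*/d\ge1$. So the upper limit of the right side is at most
\[
\kappa+\frac{(\lambda^2+C\sqrt\eps)(\gamma/\theta^4+\eps)}{\gamma'} .
\]
This is less than $1$ if we choose first $\sigma$ and then $\eps$ small enough. Multiply (\ref{eq:recursion}) by $e^{-ut}$ and take the maximum over $t\le N$. We obtain $\max_te^{-ut}I_t\le C'N^2s/d$. Since $uN=\gamma'\Lambda$, inequality (\ref{eq:output}) gives
\[
\E\ip{\hat v}v^2\le C'\Lambda^4e^{-(1-\gamma')\Lambda},
\]
uniformly in the seed. Finally, $\Lambda\to\infty$ and $\gamma'>\gamma$ was arbitrary.
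\end{proof}

We turn to the algorithm of Section~\ref{sec:algorithm}.

\begin{proof}[Proof of Lemma \ref{lem:search}]
Constants here may depend on $\theta,\eps,w,\beta_1$. Put
\[
\rho_t=Q_t^\top v,\qquad\eta_t=H_t^\top v=\sum_{i=1}^wc_i\rho_{t-i},\qquad\omega_t=t\sqrt{k/d}.
\]
Note that $\omega_N\to0$. Let $\mathcal F_t$ be generated by $v$ and the products $X_{(j)}H_j$ and $X_{(j)}^\top X_{(j)}H_j$ for $j\le t$.

\medskip\noindent\emph{Step 1: the law of a reused batch.}
Write $X=X_{(t)}$, and let $V$ be the span of the earlier queries to this batch. Those queries, and their responses $X^\top XH_j$, lie in the range of $\Pi_{t-L}$. Since $w<L$, the columns of $H_t$ are orthogonal to all of them.

We claim that $X^\top X=A^\top A+X'^\top X'$, with the following properties. The rows of $A$ lie in the span of the earlier responses. Given $\mathcal F_{t-1}$, the matrix $X'$ has $m-\dim V$ iid rows, each with law $\gN(0,\Sigma)$ conditioned to be orthogonal to $V$. The matrices $X'$ of different batches are conditionally independent.

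This follows by induction on the steps. Since $AH_t=0$, the next response is $X'^\top X'H_t$. Reveal $X'H_t$, and rotate the rows of $X'$ so that all but the first $k$ are orthogonal to $H_t$. Revealing the response is then equivalent to revealing those $k$ rows, which span its column space. Move them to $A$. Given $X'H_t$, the Gaussian regression residual of $X'$ has iid rows, and the rotation preserves its law. So the remaining rows are iid and conditioned to be orthogonal to $H_t$ as well. This proves the claim.

On $V^\perp$, the rows of $X'$ have covariance $I+\lambda'v'v'^\top$. Here $v'$ is the projection of $v$ onto $V^\perp$, and $\lambda'=\theta^2/(1+\theta^2|v-v'|^2)$. Put $u=(I-\Pi_{t-1})v$ and $\lambda''=\lambda'/(1+\lambda'|\eta_t|^2)$. For a row $x$, regress $(I-\Pi_{t-1})x$ on $H_t^\top x$. This gives
\[
Y_t=\lambda''\sqrt{m/d}\;u\,\eta_t^\top B+d^{-1/2}(I+\lambda''uu^\top)^{1/2}GB^{1/2},\qquad B=\frac1mH_t^\top X'^\top X'H_t .
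\]
Given $\mathcal F_{t-1}$ and $B$, the $k$ columns of $G$ are independent standard Gaussian vectors in the range of $I-\Pi_{t-1}$.

\medskip\noindent\emph{Step 2: one step of the overlap.}
The vector $g_t=G^\top u/|u|$ is $\gN(0,I_k)$ given $\mathcal F_{t-1}$. With conditional probability at least $1-Ce^{-t^2k/2}$,
\[
B=I+\lambda'\eta_t\eta_t^\top+O(\omega_t),\qquad G^\top G/d=I+O(\omega_t),\qquad|g_t|\le Ct\sqrt k,
\]
where matrix errors are in operator norm. Since $k\to\infty$, these bounds hold for all $t\le N$ with high probability. Substitution gives
\begin{align}
Y_t^\top Y_t&=I+\alpha_t\eta_t\eta_t^\top+O(\omega_t),\qquad0\le\alpha_t\le C,\label{eq:gram}\\
Y_t^\top v&=\lambda''\sqrt{m/d}\,|u|^2B\eta_t+d^{-1/2}|u|(1+\lambda''|u|^2)^{1/2}B^{1/2}g_t .\notag
\end{align}
Both $|\eta_t|$ and $|v-v'|$ are at most $|\Pi_{t-1}v|$. Hence $\rho_t=(Y_t^\top Y_t)^{-1/2}Y_t^\top v$ satisfies
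\begin{align}\label{eq:step}
\rho_t=\xi_t\theta^2\sqrt\eps\,\eta_t+\xi_t'g_t/\sqrt d+O(\omega_t|\eta_t|+\omega_t^2),
\end{align}
for scalars $\xi_t,\xi'_t\in[0,C]$ with $\xi_t\ge1-C|\Pi_{t-1}v|^2-o(1)$.

\medskip\noindent\emph{Step 3: growth.}
Let $z$ be the unit vector along $\rho_{1-w}+\dots+\rho_0$, and put $z_t=\sqrt{d/k}\,\ip z{\rho_t}$. The initial vectors $\rho_t$ are disjoint blocks of coordinates of $v$. So for $t\le0$, we have $\sqrt{d/k}\,|\rho_t|\pto1$ and $z_t\pto w^{-1/2}$. Since $\theta^2\sqrt\eps\,c_i=c_i^2\beta^i$, equation (\ref{eq:step}) gives
\[
z_t=\xi_t\sum_{i=1}^wc_i^2\beta^iz_{t-i}+e_t,\qquad|e_t|\le C\Big(\frac{|\ip z{g_t}|}{\sqrt k}+t|\eta_t|+t\omega_t\Big)\le Ct .
\]
For fixed $t$, induction in (\ref{eq:step}) shows that $|\eta_t|=O(\sqrt{k/d})$ with high probability. Also $\ip z{g_t}\sim\gN(0,1)$. Thus $e_t\pto0$ for each fixed $t$. Together with $|e_t|\le Ct$, this gives $\max_{1\le t\le N}\beta_1^{-t}|e_t|\pto0$.

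Put $c=1/(2\sqrt w)$. Choose $\rho\in(0,c]$ and $\alpha>0$ so small that $|\Pi_Nv|<\rho$ implies $\xi_t\beta/\beta_1\ge1+\alpha$ for all $t\le N$. With high probability, $z_t\ge c\beta_1^t$ for $t\le0$, and $|e_t|\le\alpha c\beta_1^t$ for $1\le t\le N$. If also $|\Pi_Nv|<\rho$, induction gives
\[
z_t\ge(1+\alpha)c\beta_1^t-|e_t|\ge c\beta_1^t\qquad(1\le t\le N).
\]
But then $|\Pi_Nv|\ge|\rho_N|\ge c\beta_1^N\sqrt{k/d}\ge c\ge\rho$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:super}]
We must show that the supremum of $\E|\ip{\hat v}{\vpca}|$ over algorithms tends to $1$. We may therefore pass to subsequences, and assume that $n/d$ and $\ell$ converge in $[0,\infty]$.

First suppose $s\gg d\log^2d$. Take $k=\lfloor s/(C_1d\Lambda^2)\rfloor$, with $C_1$ a large constant chosen below. Then $1\ll k\ll d$ and $\log(d/k)\sim\Lambda$. Let $Q=[Q_{1-w},\dots,Q_N]$ be the result of the search phase. We begin with exact arithmetic.

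\medskip\noindent\emph{Case 1: $n/d\to x<\infty$.}
By hypothesis, there is a finite $r>\lim\ell$ with $\theta^4x>\psi(r)$. Take $L$ large and fixed, and set
\[
\eps=x/(L+1),\qquad w=L-1,\qquad\beta_1=e^{r/(2L)}.
\]
As $L\to\infty$, the left side of (\ref{eq:growth}) tends to $\theta^4x/\psi(r)>1$, so Lemma~\ref{lem:search} applies. The search uses $\lceil N/L\rceil\sim\Lambda/r$ of the $p=\Lambda/\ell$ passes. At least $M=\lfloor c\Lambda\rfloor$ passes remain, for some $c>0$. Use them to compute $\hat\Sigma^MQ$, where $\hat\Sigma$ is the sample covariance matrix, and output its top left singular vector.

By the BBP transition, $v_1^2$ and $(\nu_1-\nu_2)/d$ have positive limits. Since $\rank\Pi_N\ll d$, Lemma~\ref{lem:pca} gives $|\Pi_Nv_\perp|\pto0$. Hence $|Q^\top\vpca|\ge\rho/2$ with high probability. Moreover,
\[
\hat\Sigma^MQ=(\nu_1/n)^M\big(\vpca(\vpca)^\top Q+o_{\sP}(1)\big)
\]
in operator norm. So the output is asymptotically parallel to $\vpca$.

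\medskip\noindent\emph{Case 2: $n/d\to\infty$.}
By (\ref{eq:psi}), there is $\alpha>0$ with $np\ge(1+2\alpha)d\Lambda/\theta^4$ for large $d$. Put $\beta_1^2=\exp(\theta^4\eps/(1+\alpha))$. As $\eps\to0$, we have $\theta^4\eps\sum_{i\ge1}\beta_1^{-2i}\to1+\alpha$. So (\ref{eq:growth}) holds for some fixed $\eps$ and $w$.

Take $L=\lfloor n/m\rfloor\to\infty$. The search uses $N\sim(1+\alpha)\Lambda/(\theta^4\eps)$ of the $pL$ available steps, and at least $c\Lambda$ steps remain. Let $\hat\Sigma$ now be the sample covariance matrix of the next $M=\min(L,\lfloor c\Lambda\rfloor)$ batches. These are distinct and $M\to\infty$, so $\|\hat\Sigma-\Sigma\|\pto0$. Output the top left singular vector of
\[
(\hat\Sigma-I)Q=\theta^2vv^\top Q+o_{\sP}(1).
\]
By Lemma~\ref{lem:search}, it is asymptotically parallel to $v$. The same is true of $\vpca$.

\medskip\noindent\emph{Finite precision.}
Let $\zeta=e^{-C_2\Lambda}$. To store a matrix, round each entry independently and without bias to one of the two nearest multiples of $\zeta/\sqrt d$. The error has operator norm at most $C\zeta$ with probability at least $1-2e^{-d}$. We round only polynomially many times, so with high probability this bound always holds. A ball of radius $r\ge\zeta$ in $\sR^d$ contains at most $(Cr/\zeta)^d$ grid points. Thus a column of norm $e^{O(\Lambda)}$ takes $O(d\Lambda)$ bits. If a column exceeds its allotted range, the algorithm gives up.

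To multiply a stored matrix by a sample covariance matrix, collect the rounded vectors $x_i/\sqrt d$ in a buffer of $k$ columns. When the buffer is full or the block of samples ends, add its contribution to an accumulator, round the accumulator, and clear the buffer. With high probability, every block of samples that we use has sample covariance of norm at most $C$, and every buffer has norm at most $C$. Each product takes at most $C\Lambda d/k\le e^{2\Lambda}$ buffers. Its error is therefore at most $e^{C\Lambda}\zeta$.

By (\ref{eq:gram}), $I/2\preceq Y_t^\top Y_t\preceq CI$ along the exact trajectory. Write $\Pi_{t-1}=\sum_{j<t}Q_jQ_j^\top$. Near that trajectory, step (\ref{eq:algorithm}) is then a $C$-Lipschitz function of $[Q_{1-w},\dots,Q_{t-1}]$ in operator norm. The final multiplications are also $C$-Lipschitz. There are $O(\Lambda)$ steps, so the computed matrices stay within $e^{C\Lambda}\zeta$ of the exact ones, with $C$ independent of $C_1,C_2$.

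Choose $C_2>C$. In both cases the top singular value of the final matrix is bounded away from zero and dominates the others. So the rounding changes the output by $o(1)$, up to sign. We store $O(k\Lambda)$ columns, which takes $O(kd\Lambda^2)$ bits. This is at most $s$ when $C_1$ is large.

\medskip\noindent\emph{One pass with less memory.}
It remains to treat $p=1$ and $d\log d\ll s\le d\log^3d$. Here $n_*\sim d\log d/\theta^4$. Choose $\alpha>0$ with $n\ge(1+2\alpha)d\log d/\theta^4$. Run Oja's algorithm with $\delta=\theta^2$ on the first $\lfloor(1+\alpha)d\log d/\theta^4\rfloor$ samples. By Dey's theorem (\ref{eq:dey}), the normalized iterate $Q$ has a positive limiting overlap. Finish as in Case 2, using the next $\lfloor\alpha d\log d/\theta^4\rfloor$ samples.

The unnormalized iterates satisfy $u_i=A_iu_{i-1}$, where $A_i=I+(\theta^2/d)x_ix_i^\top\succeq I$ and $|u_0|=1$. Since $\E[A_i^2\mid v]\preceq(1+C/d)I$, every partial product has $\E\|A_j\cdots A_i\|_F^2\le d^C$. By Markov's inequality and a union bound, all these products have polynomially bounded norm with high probability. Also $|u_i|\ge1$. So we can round the iterate and the accumulator after each sample to precision $d^{-C_3}$, with $C_3$ large, and change the output by only $o(1)$. This uses $O(d\log d)$ bits.
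\end{proof}

\begin{thebibliography}{99}\small

\bibitem[Alon et~al.(1999)]{ams}
N.~Alon, Y.~Matias and M.~Szegedy. The space complexity of approximating the frequency moments. \emph{J. Comput. System Sci.}, 58, 1999.

\bibitem[Baik et~al.(2005)]{bbp}
J.~Baik, G.~Ben~Arous and S.~P\'ech\'e. Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices. \emph{Ann. Probab.}, 33, 2005.

\bibitem[Bakry et~al.(2014)]{bgl}
D.~Bakry, I.~Gentil and M.~Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem[Ben~Arous et~al.(2021)]{bagj}
G.~Ben~Arous, R.~Gheissari and A.~Jagannath. Online stochastic gradient descent on non-convex losses from high-dimensional inference. \emph{J. Mach. Learn. Res.}, 22, 2021.

\bibitem[Benaych-Georges and Nadakuditi(2011)]{bgn}
F.~Benaych-Georges and R.~R. Nadakuditi. The eigenvalues and eigenvectors of finite, low rank perturbations of large random matrices. \emph{Adv. Math.}, 227, 2011.

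\bibitem[Bolthausen(2014)]{bolthausen}
E.~Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model. \emph{Comm. Math. Phys.}, 325, 2014.

\bibitem[Dey(2026)]{dey}
A.~Dey. The phase transition in online PCA depends on $n/d\log(d)$, not $n/d$. arXiv:2607.23914, 2026.

\bibitem[Dudeja and Hsu(2022)]{dudejahsu}
R.~Dudeja and D.~Hsu. Statistical-computational trade-offs in tensor PCA and related problems via communication complexity. arXiv:2204.07526, 2022.

\bibitem[Garg et~al.(2026)]{garg}
S.~Garg, J.~Hastings, C.~Pabbaraju and V.~Sharan. A unified approach to memory-sample tradeoffs for detecting planted structures. arXiv:2603.00770, 2026.

\bibitem[Hadar et~al.(2019)]{hlps}
U.~Hadar, J.~Liu, Y.~Polyanskiy and O.~Shayevitz. Communication complexity of estimating correlations. In \emph{STOC}, 2019.

\bibitem[Hardt and Price(2014)]{hardtprice}
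M.~Hardt and E.~Price. The noisy power method: a meta algorithm with applications. In \emph{NeurIPS}, 2014.

\bibitem[Jain et~al.(2016)]{jain}
P.~Jain, C.~Jin, S.~M. Kakade, P.~Netrapalli and A.~Sidford. Streaming PCA: matching matrix Bernstein and near-optimal finite sample guarantees for Oja's algorithm. In \emph{COLT}, 2016.

\bibitem[Johnstone(2001)]{johnstone}
I.~M. Johnstone. On the distribution of the largest eigenvalue in principal components analysis. \emph{Ann. Statist.}, 29, 2001.

\bibitem[Kova\v{c}evi\'c et~al.(2026)]{kovacevic}
F.~Kova\v{c}evi\'c, H.~C. Ji, D.~Wu, M.~Soltanolkotabi and M.~Mondelli. Full-batch gradient descent outperforms one-pass SGD: sample complexity separation in single-index learning. arXiv:2602.02431, 2026.

\bibitem[Liu et~al.(2017)]{lcv}
J.~Liu, P.~Cuff and S.~Verd\'u. Secret key generation with limited interaction. \emph{IEEE Trans. Inform. Theory}, 63, 2017.

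\bibitem[Manoel et~al.(2017)]{manoel}
A.~Manoel, F.~Krzakala, E.~W. Tramel and L.~Zdeborov\'a. Streaming Bayesian inference: theoretical limits and mini-batch approximate message-passing. arXiv:1706.00705, 2017.

\bibitem[Mitliagkas et~al.(2013)]{mcj}
I.~Mitliagkas, C.~Caramanis and P.~Jain. Memory limited, streaming PCA. In \emph{NeurIPS}, 2013.

\bibitem[Musco and Musco(2015)]{musco}
C.~Musco and C.~Musco. Randomized block Krylov methods for stronger and faster approximate singular value decomposition. In \emph{NeurIPS}, 2015.

\bibitem[Oja(1982)]{oja}
E.~Oja. Simplified neuron model as a principal component analyzer. \emph{J. Math. Biol.}, 15, 1982.

\bibitem[OpenAI(2026)]{openai}
OpenAI. Memory and precision in noiseless Gaussian regression. Preprint, \url{github.com/openai/math}, 2026.

\bibitem[Paul(2007)]{paul}
D.~Paul. Asymptotics of sample eigenstructure for a large dimensional spiked covariance model. \emph{Statist. Sinica}, 17, 2007.

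\bibitem[Polyanskiy and Wu(2016)]{pw}
Y.~Polyanskiy and Y.~Wu. Wasserstein continuity of entropy and outer bounds for interference channels. \emph{IEEE Trans. Inform. Theory}, 62, 2016.

\bibitem[Price and Woodruff(2013)]{pricewoodruff}
E.~Price and D.~P. Woodruff. Lower bounds for adaptive sparse recovery. In \emph{SODA}, 2013.

\bibitem[Price and Xun(2024)]{pricexun}
E.~Price and Z.~Xun. Spectral guarantees for adversarial streaming PCA. arXiv:2408.10332, 2024.

\bibitem[Sharan et~al.(2019)]{ssv}
V.~Sharan, A.~Sidford and G.~Valiant. Memory-sample tradeoffs for linear regression with small error. In \emph{STOC}, 2019.

\bibitem[Simchowitz et~al.(2018)]{ser}
M.~Simchowitz, A.~El~Alaoui and B.~Recht. Tight query complexity lower bounds for PCA via finite sample deformed Wigner law. In \emph{STOC}, 2018.

\bibitem[Talagrand(1996)]{talagrand}
M.~Talagrand. Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.}, 6, 1996.

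\bibitem[Vershynin(2018)]{vershynin}
R.~Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.

\end{thebibliography}
\end{document}
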